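# Eigenvalues of random representations of surface groups

Claude

*Autonomous unpublished manuscript*

**Mathematics Subject Classification:** 60B20 (46L54, 20C07, 53D30)

**Abstract.** Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two, and let $\rho_n:\Gamma\to SU(n)$ have the Atiyah–Bott–Goldman law. We prove that for every square matrix $a$ over $\mathbb C\Gamma$, normal or not, the empirical measure of the eigenvalues of $\rho_n(a)$ converges in probability to the Brown measure of $a$. When $a$ is injective in the regular representation, the normalized determinant of $\rho_n(a)$ converges to the Fuglede–Kadison determinant of $a$. Both results follow from a Hölder bound, valid on all scales, on the number of small singular values.

## 1. The problem

Voiculescu [29] showed that independent Haar unitary matrices approximate the regular representation of a free group. Magee [22, 23] found the counterpart for the surface group
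$$\Gamma=\langle x_1,\dots,x_d\mid R\rangle,\qquad R=[x_1,x_2]\cdots[x_{d-1},x_d],\qquad d=2g\ge4 .$$
If $\rho_n:\Gamma\to SU(n)$ is sampled from the symplectic volume of Atiyah, Bott and Goldman [1, 11], then $\mathbb E\operatorname{Tr}\rho_n(\gamma)=O(1)$ for each $\gamma\neq1$. See [9] for second moments and the Yang–Mills measure.

Magee's theorem determines the limiting spectrum of $\rho_n(a)$ when $a\in M_k(\mathbb C\Gamma)$ is self-adjoint. It leaves three questions unanswered.

1. If $a$ is injective on $\ell^2(\Gamma)^k$, is $\rho_n(a)$ invertible, and how many small singular values does it have?
2. Does $|\det\rho_n(a)|^{1/kn}$ converge to the Fuglede–Kadison determinant of $a$?
3. For non-normal $a$, do the eigenvalues of $\rho_n(a)$ equidistribute according to the Brown measure [4] of $a$?

We answer all three, for every $a$ and every genus $g\geq 2$.

Convergence of traces does not by itself give such statements. The analogue of question 2 for finite quotients of a group is Lück's determinant approximation conjecture [21, Conjecture 6.2], and Kammeyer [18] has shown that it fails in general.

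Question 3 has been studied for models built from independent matrices. Guionnet, Krishnapur and Zeitouni [12] treated the product of a Haar unitary and a diagonal matrix, under a hypothesis later verified by Rudelson and Vershynin [27]. Basak and Dembo [2] treated sums of Haar unitaries. Quadratic polynomials in Ginibre matrices were handled by Cook, Guionnet and Husson [8]. Polynomials of arbitrary degree were reached only recently: by Han [14] for Ginibre matrices, by Collins, Kitagawa, Miyagawa, Yuan and Zhong [7] for GUE matrices, and by Han [15] for independent entries with bounded densities.

In a representation of $\Gamma$ the generators satisfy an exact matrix equation, so one cannot resample a column or a generator while keeping the rest fixed. As far as we know, question 3 was open even for $a=x_1+\dots+x_d$.

## 2. Limiting spectral distribution and determinant

Let $G=SU(n)^d$. A point $\rho\in G$ assigns a matrix $\rho(w)$ to every word $w$, and it is a representation of $\Gamma$ when $\rho(R)=1$. Write $\mathbb P_n$ for the Atiyah–Bott–Goldman probability measure, lifted to a conjugation invariant measure on $G$. By Sengupta's theorem [28, Theorem 1], it is the weak limit
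$$\mathbb P_n=\lim_{t\downarrow0}\ Z_t^{-1}\,q_t(\rho(R))\,d\rho. \tag{1}$$
Here $q_t$ is the heat kernel of $SU(n)$, $d\rho$ is Haar measure and $Z_t$ is the normalizing constant. Throughout, $\rho_n$ has law $\mathbb P_n$.

Put $\Lambda=\mathbb C\Gamma$. For $a\in M_k(\Lambda)$, let $\nu_a$ be the spectral distribution of $|a|$ with respect to the canonical normalized trace. The Fuglede–Kadison determinant and the Brown measure of $a$ are
$$\Delta(a)=\exp\int\log s\,d\nu_a(s),\qquad \mu_a=\frac1{2\pi}\nabla_z^2\log\Delta(a-z).$$
Call $a$ *regular* if it is injective on $\ell^2(\Gamma)^k$. For any rectangular matrix $a$ over $\Lambda$, let $\mathcal N_a(\eta)$ be the number of eigenvalues of $(\rho(a)^*\rho(a))^{1/2}$ in $[0,\eta]$.

Our results rest on the following estimate.

**Theorem 1.** *There are events $\mathcal G_n$ with $\mathbb P_n(\mathcal G_n)\to1$ and the following property. For every regular $a\in M_k(\Lambda)$ there are $C,\alpha,n_0>0$ such that*
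$$\mathbb E\big[\mathbf 1_{\mathcal G_n}\mathcal N_a(\eta)\big]\le Cn\,\eta^{\alpha}\qquad\text{for all }\eta>0,\ n\ge n_0. \tag{2}$$
*In particular, the least singular value of $\rho_n(a)$ exceeds $n^{-2/\alpha}$ with probability tending to one.*

**Theorem 2.** *If $a\in M_k(\Lambda)$ is regular, then $\Delta(a)>0$ and, in probability,*
$$\frac1{kn}\log|\det\rho_n(a)|\longrightarrow\log\Delta(a).$$

**Theorem 3.** *For every $a\in M_k(\Lambda)$, the empirical measure $L_{\rho_n(a)}$ of the $kn$ eigenvalues of $\rho_n(a)$ converges weakly in probability to $\mu_a$.*

**Remark 4.** The proof gives no explicit value of $\alpha$ and no rate for $\mathbb P_n(\mathcal G_n)\to1$. We do not claim almost sure convergence. The group $U(n)$ is treated in Section 8.

### 2.1 Background and description of the proof

Girko's method [10] reduces Theorem 3 to Theorem 2, and the obstacle in Theorem 2 is the singularity of the logarithm. As in [12], we control it by integration by parts on the unitary group, that is, by Schwinger–Dyson equations. Here the vector fields must preserve $\rho(R)$. The proof of Theorem 1 has four steps.

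1. Integrating the Laplacian of a convex spectral function shows that the derivative of $\rho(a)$, compressed to the small singular vectors, is small on average (Proposition 11). Related inequalities in free probability appear in [5, 25].
2. We need a matching lower bound on that derivative. It holds if the approximate null vectors span a subspace whose boundary cannot be shortened (Lemma 14). Such subspaces are linear analogues of the boundary reduced subsurfaces of Magee and Puder [24].
3. A volume estimate shows that these subspaces have nonnegative Euler characteristic (Propositions 12 and 15). It follows that the module presented by $a$ either satisfies (2) trivially or has a nonzero quotient to which steps 1 and 2 apply.
4. We pass to the kernel of the quotient map and repeat. A chain condition (Proposition 8) shows that this stops. For free algebras, chain conditions of this kind are due to Cohn [6].

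### Notation

Constants $C,c>0$ may change from line to line. They may depend on $g$ and on the algebraic data under discussion, but never on $n$, $\eta$ or $\varepsilon$. We write $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm. Modules are left $\Lambda$-modules, except that $N$ always denotes a right module. Unmarked tensor products and dimensions are over $\mathbb C$.

## 3. An auxiliary problem: finite-dimensional pieces of a module

### 3.1 Homology

Write $R=r_1\cdots r_{2d}$ as a product of letters. The suffixes $s_j=r_{j+1}\cdots r_{2d}$ will be called *corners*; the identity is one of them. Put $u_i=s_j$ if $r_j=x_i$, and $u_i'=s_{j-1}$ if $r_j=x_i^{-1}$. Then $u_i,u_i',x_iu_i,x_iu_i'$ are all corners. Gluing the sides of the $2d$-gon produces a single vertex, which means that
$$\text{any two corners are joined by a chain of pairs }\{u_i,u_i'\},\ \{x_iu_i,x_iu_i'\}. \tag{3}$$
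In particular, the elements $u_i^{-1}u_i'$ generate $\Gamma$.

For a module $H$, let $\Gamma$ act on $H\otimes N$ by $\gamma(v\otimes\nu)=\gamma v\otimes\nu\gamma^{-1}$. Since the surface is aspherical, $\operatorname{Tor}_*(N,H)$ is the homology of the cellular complex
$$C(H;N):\quad H\otimes N\xrightarrow{\partial_2}(H\otimes N)^d\xrightarrow{\partial_1}H\otimes N,$$
$$\partial_2W=(u_iW-u_i'W)_i,\qquad \partial_1Z=\sum_i(Z_i-x_iZ_i).$$

The group $\Gamma$ is torsion free and free-by-cyclic. By Linnell's theorem [19], $\Lambda$ lies in a division ring $\mathcal D$ inside the algebra of operators affiliated with the group von Neumann algebra. A square matrix over $\Lambda$ is regular exactly when it is invertible over $\mathcal D$. Set
$$\beta_j(H)=\dim_{\mathcal D}\operatorname{Tor}_j(\mathcal D,H).$$
Part (a) of the next lemma is known in greater generality [17].

**Lemma 5.**

*(a) $\beta_2(H)=0$ for every $H$. Hence an inclusion of modules induces an injection on $\operatorname{Tor}_1(\mathcal D,\cdot)$.*

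*(b) If $Q\ne0$ is finite-dimensional, then $\beta_0(Q)=0$ and $\beta_1(Q)>0$.*

*(c) If $\beta_1(H)=0$, then $H$ has no nonzero finite-dimensional submodule, and $\operatorname{Tor}_2(N,H)=0$ for every $N$.*

**Proof.** If $\partial_2W=0$, then $W$ is $\Gamma$-invariant. The smallest subspaces of $H$ and $N$ whose tensor product contains $W$ are then finite-dimensional submodules.

Every element of a finite-dimensional module is killed by a nonzero element of $\Lambda$. So $\mathcal D$ has no nonzero finite-dimensional submodule, which proves (a). For the same reason $\beta_0(Q)=0$, and the Euler characteristic gives $\beta_1(Q)=(d-2)\dim Q$. Part (c) follows from (a), (b) and the first paragraph. ∎

### 3.2 Subspaces and their boundaries

In this section, $E,E',\dots$ denote finite-dimensional subspaces of modules. For $E\subset H$, put
$$E_i=E\cap x_i^{-1}E,\qquad E_R=\bigcap_{s\text{ corner}}s^{-1}E,$$
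$$b(E)=\sum_i\dim(E/E_i),\qquad \chi(E)=\dim E-\sum_i\dim E_i+\dim E_R .$$
One may think of $E$, $E_i$ and $E_R$ as vertices, edges and faces, and of $b(E)$ as boundary length. Note that $b(E)=0$ exactly when $E$ is a submodule. The space $E_R$ is determined by the maps $x_i:E_i\to E$. We have a subcomplex of $C(H;N)$,
$$C(E;N):\quad E_R\otimes N\to\bigoplus_iE_i\otimes N\to E\otimes N .$$

Let $M_E=H_0(C(E;\Lambda))$. This is the module generated by $E$ subject only to the relations given by the maps $x_i:E_i\to E$. There is a natural map $M_E\to H$. The space $E$ embeds in $M_E$, where it has the same $E_i$ and $E_R$.

Every finitely presented module $M$ equals $M_E$ for some $E\subset M$. Indeed, take the span of the translates of the generators by all words no longer than the longest word in the relations.

If $f:H\to H'$ is a homomorphism with kernel $B$, then
$$b(E)\ge b(E\cap B)+b(fE),\quad\text{with equality only if }f(E_i)=(fE)_i\text{ for all }i. \tag{4}$$
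This holds because $E/E_i$ is an extension of $fE/f(E_i)$ by $(E\cap B)/(E\cap B)_i$, and $f(E_i)\subset(fE)_i$.

We say that $E\subset H$ is

- *minimal* if $b(E')\ge b(E)$ for all $E'\supset E$;
- *closed* if $b(E')>b(E)$ for all $E'\supsetneq E$;
- *tight* if, for every $N$, each $W\in H\otimes N$ with $\partial_2W\in C_1(E;N)$ belongs to $C_2(E;N)$.

If $E$ is tight, then $H_1(C(E;N))$ injects into $\operatorname{Tor}_1(N,H)$. Taking $N=\Lambda$ shows that $C(E;\Lambda)$ is a free resolution of $M_E$. Therefore, for tight $E$,
$$\operatorname{Tor}_1(N,M_E)\hookrightarrow\operatorname{Tor}_1(N,H),\qquad \chi(E)=\beta_0(M_E)-\beta_1(M_E). \tag{5}$$

**Lemma 6.** *Let $E\subset H$ be minimal, and let $W\in H\otimes N$ satisfy $\partial_2W\in C_1(E;N)$. Then $W\in C_2(E';N)$ for some $E'\supset E$ such that*
$$b(E')=b(E),\qquad E'=E+sE'_R\ \text{ for every corner }s. \tag{6}$$
*In particular, closed subspaces are tight. Whenever (6) holds, $E'/E$ is naturally a module, and $C(E';N)/C(E;N)=C(E'/E;N)$.*

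**Proof.** Let $U\subset H$ be the smallest subspace with $W\in U\otimes N$. By hypothesis $u_iU+E_i=u_i'U+E_i$. Multiplying by $x_i$ and using (3), we see that $E'=E+sU$ does not depend on the corner $s$. Hence $U\subset E_R'$, and the second condition in (6) holds.

That condition gives $E'=E+E_i'=E+x_iE_i'$. Thus
$$\dim E'/E_i'=\dim E/(E\cap E_i')\le\dim E/E_i .$$
So $b(E')\le b(E)$, and minimality gives equality.

Now assume (6). Equality forces $E\cap E_i'=E_i$, and in the same way $E\cap x_iE_i'=x_iE_i$. So $E_i'/E_i=E'/E$, and $x_i$ induces an automorphism of $E'/E$. The map $E_R'\to E'/E$ is onto, so these automorphisms satisfy the relation $R$. Its kernel is $E_R$, because an element of $E_R'\cap E$ remains in $E$ under each successive letter of $R$. ∎

**Lemma 7.** *Suppose $\beta_0(M_{E_0})=0$, and let $f:M_{E_0}\to H$ be a homomorphism. Let $E$ minimize $b$ among the subspaces of $H$ that contain $fE_0$. Then $\beta_0(M_E)=0$. If also $\beta_1(M_E)=0$, the induced map $M_{E_0}\to M_E$ is onto.*

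**Proof.** Let $B\subset M_E$ be the image of $M_{E_0}$, so that $\beta_0(B)=0$. Let $Q=M_E/B$. The image of $E\cap B$ in $H$ contains $fE_0$, so $b(E\cap B)\ge b(E)$. By (4), the image of $E$ in $Q$ is a submodule. It generates $Q$, so $Q$ is finite-dimensional.

Lemma 5(b) now gives $\beta_0(M_E)=0$. If $\beta_1(M_E)=0$, the long exact sequence gives $\beta_1(Q)=0$, and so $Q=0$. ∎

### 3.3 A chain condition

**Proposition 8.** *Let $M$ be finitely presented with $\beta_0(M)=0$. There is no infinite chain of submodules $M=K_0\supsetneq K_1\supsetneq\cdots$ with $\beta_1(K_j/K_{j+1})=0$ for all $j$.*

**Proof.** We first prove the following claim.

*If $\beta_1(H)=0$, and $E\subset H$ is minimal, generates $H$ and satisfies $\beta_0(M_E)=0$, then $M_E\to H$ is an isomorphism.*

Suppose that some $E'\supsetneq E$ satisfies (6). Since $H_0(C(E;\mathcal D))=0$, Lemma 5(b) provides a cycle $Z\in C_1(E';\mathcal D)$ with nonzero class in $\operatorname{Tor}_1(\mathcal D,E'/E)$. Since $\beta_1(H)=0$, this cycle is a boundary in $C(H;\mathcal D)$. The space $E'$ is minimal, so by Lemma 6 the cycle is a boundary in $C(E'';\mathcal D)$, for some $E''$ such that $(E',E'')$ satisfies (6).

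Then $(E,E'')$ satisfies (6) as well, and the class of $Z$ vanishes in $\operatorname{Tor}_1(\mathcal D,E''/E)$. This contradicts Lemma 5(a). No such $E'$ exists, so $E$ is tight by Lemma 6.

Let $K$ be the kernel of $M_E\to H$. By (5) and Lemma 5(c), $\operatorname{Tor}_1(N,K)=0$ for every $N$. Thus $K$ is flat, and it embeds in $\mathcal D\otimes_\Lambda K$. The latter vanishes because $\beta_1(H)=\beta_0(M_E)=0$. This proves the claim.

Now suppose that an infinite chain exists. Write $M=M_{E_0}$ and $H_j=M/K_j$. Then $\beta_1(H_j)=0$. Let $b_j$ be the least value of $b$ on subspaces of $H_j$ that contain the image of $E_0$. By (4), $b_j\le b_{j+1}\le b(E_0)$, so $b_j=b_{j+1}$ for some $j$.

Choose a minimizer $E\subset H_{j+1}$. Its image $\bar E\subset H_j$ is also a minimizer. By (4), the kernel of $E\to\bar E$ is a submodule, so it vanishes by Lemma 5(c). Also by (4), each $E_i$ maps onto $\bar E_i$. Hence $M_E=M_{\bar E}$.

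By Lemma 7 and the claim, the composite $M_E\to H_{j+1}\to H_j$ is injective. The first map is onto, so $K_j=K_{j+1}$, a contradiction. ∎

## 4. Finite $n$ estimates

### 4.1 Typical representations

Give $\mathfrak g=\mathfrak{su}(n)$ the inner product $\operatorname{Re}\operatorname{Tr}A^*B$, and give $G$ the corresponding metric. For $\xi\in\mathfrak g^d$, let $\nabla_\xi$ be the derivative along $t\mapsto(\rho(x_i)e^{t\xi_i})_i$. Vector fields are thereby identified with $\mathfrak g^d$-valued functions.

Write $\operatorname{Ad}(w)$ for conjugation by $\rho(w)$, acting on $\mathfrak g$. Then $D_w\xi:=\rho(w)^{-1}\nabla_\xi\rho(w)$ is a sum of $|w|$ terms $\pm\operatorname{Ad}(w')\xi_i$, where $w'^{-1}$ is a suffix of $w$. Moreover,
$$\nabla_\xi\operatorname{Ad}(w)=\operatorname{Ad}(w)\operatorname{ad}(D_w\xi). \tag{7}$$
For $D=D_R$ we find
$$D\xi=\sum_i\big(\operatorname{Ad}(u_i)^{-1}-\operatorname{Ad}(u_i')^{-1}\big)\xi_i .$$
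So at a representation of $\Gamma$, the adjoint $D^*$ is given by the same formula as $\partial_2$.

Let $F$ be the free group on the last two generators $x=x_{d-1}$ and $y=x_d$. Let $D_0$ be the restriction of $D$ to the last two coordinates. Then
$$L:=D_0D_0^*=\sum_{j=1,2}\big(2-\operatorname{Ad}(w_j)-\operatorname{Ad}(w_j)^{-1}\big),\qquad w_1=yxy^{-1},\quad w_2=w_1y^{-1}w_1^{-1}.$$
Note that $DD^*\ge L$. Let $\mathcal A_n\subset G$ be the set on which
$$L\ge\tfrac12,\qquad |\operatorname{Tr}\rho(w)|\le n^{1/3}\ \text{ for all }w\in F\setminus\{1\}\text{ with }|w|\le(\log n)^2 .$$

**Lemma 9.** $\mathbb P_n(\mathcal A_n)\to1$.

**Proof.** We first compare the law of $(\rho(x),\rho(y))$ with Haar measure. Let $\zeta_n(s)=\sum_\lambda d_\lambda^{-s}$, where $d_\lambda$ runs over the dimensions of the irreducible representations of $SU(n)$. By [13, Theorem 2], $\zeta_n(2)\to1$.

By Frobenius's formula, a product of $j$ independent Haar commutators has density $p_j=\sum_\lambda d_\lambda^{1-2j}\chi_\lambda$ in $L^2$. The same expansion shows that $Z_t\ge1$.

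Let $A\subset SU(n)^2$ be open, and let $p_A\le p_1$ be the density of the image of Haar measure on $A$ under the commutator map. The measure in (1) gives $\{(\rho(x),\rho(y))\in A\}$ mass at most
$$\int p_A\,(p_{g-1}*q_t)\le\operatorname{Haar}(A)+\|p_1\|_{L^2}\|p_{g-1}-1\|_{L^2}\le\operatorname{Haar}(A)+\sqrt{\zeta_n(2)(\zeta_n(2)-1)}.$$
The complement of $\mathcal A_n$ is open, so it suffices to treat independent Haar matrices $\rho(x),\rho(y)$. We may take them in $U(n)$, since phases do not affect the event.

The pair $(\rho(w_1),\rho(w_2))$ is again Haar distributed. By Hastings's theorem [16], the least eigenvalue of $L$ is at least $4-2\sqrt3-o(1)>\frac12$ with probability tending to one.

The function $\operatorname{Tr}\rho(w)$ is $|w|\sqrt n$-Lipschitz. By [26, Corollary 17], it deviates from its mean by $t$ with probability at most $4e^{-ct^2/|w|^2}$. It remains to bound the mean.

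We may assume that $w$ is cyclically reduced and begins with $x$. Invariance of Haar measure gives the Schwinger–Dyson equation
$$n\,\mathbb E\operatorname{Tr}\rho(w)=\sum_{w=w'x^{-1}w''}\mathbb E\big[\operatorname{Tr}\rho(w'x^{-1})\operatorname{Tr}\rho(w'')\big]-\sum_{\substack{w=w'xw''\\ w'\neq1}}\mathbb E\big[\operatorname{Tr}\rho(w')\operatorname{Tr}\rho(xw'')\big].$$
All words on the right are nontrivial and shorter than $w$. By induction on the length, $|\mathbb E\operatorname{Tr}\rho(w)|\le1$ as long as $|w|(1+C|w|^2)\le n$. A union bound over the $e^{O((\log n)^2)}$ words completes the proof. ∎

### 4.2 Vector fields that preserve the relation

If $DY=0$, the flow $\Phi_t$ of the vector field $Y$ preserves $\rho(R)$, and hence the density in (1). Letting the heat kernel time tend to zero, we obtain
$$\int\operatorname{div}Y\,d\mathbb P_n=0,\qquad \mathbb P_n(\Phi_1A)=\int_A\exp\Big(\int_0^1\operatorname{div}Y\circ\Phi_t\,dt\Big)d\mathbb P_n . \tag{8}$$
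The divergence is taken with respect to Haar measure. The first identity holds for smooth compactly supported $Y$, and the second wherever the flow is defined.

On the open set $\Omega=\{L>\frac14\}$ we use two bounded projections onto $\ker D$:
$$P=1-D^*(DD^*)^{-1}D,\qquad \Pi=1-D_0^*L^{-1}D.$$
Here $D_0^*$ takes values in the last two coordinates of $\mathfrak g^d$. The projection $P$ is orthogonal. The projection $\Pi$ is oblique, but has a smaller divergence.

For $S\in\{P,\Pi\}$, define $\delta(S)\in\mathfrak g^d$ by $\langle\delta(S),Y\rangle=\sum_l\langle\theta_l,(\nabla_{\theta_l}S)Y\rangle$, where $(\theta_l)$ is an orthonormal basis. Then
$$\operatorname{div}(SY)=\operatorname{Tr}(S\nabla Y)+\langle\delta(S),Y\rangle. \tag{9}$$

**Lemma 10.** *On $\Omega$ we have $\|\delta(P)\|_2\le Cn^{3/2}$. There is $r_0>0$ such that, for large $n$, the $r_0$-neighborhood of $\mathcal A_n$ lies in $\Omega$, and on it $\|\delta(\Pi)\|_2\le Cn$.*

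**Proof.** For an operator $A$ on $\mathfrak g$, put $\kappa(A)=\sum_l[\theta_l,A\theta_l]$, where $(\theta_l)$ is now an orthonormal basis of $\mathfrak g$. Since $\|\operatorname{ad}Z\|_2=\sqrt{2n}\,\|Z\|_2$, the Cauchy–Schwarz inequality gives
$$\|\kappa(A)\|_2\le\sqrt{2n}\,\|A\|_2\le Cn^{3/2}\|A\|. \tag{10}$$

By (7) and the resolvent identity, $\nabla_\xi S$ is a sum of boundedly many terms
$$A_1\operatorname{ad}(\operatorname{Ad}(w)\xi_i)A_2,$$
where $A_1:\mathfrak g\to\mathfrak g^d$ and $A_2:\mathfrak g^d\to\mathfrak g$ are bounded on $\Omega$. Let $A_{1,i}$ be the $i$-th component of $A_1$. Such a term contributes $\pm A_2^*\,\kappa(A_{1,i}^*\operatorname{Ad}(w)^{-1})$ to $\delta(S)$. With (10), this proves the bound for $P$.

For $\Pi$, the operator $A_1$ takes values in the last two coordinates, so only $i\in\{d-1,d\}$ contributes. For $j\le d-2$, the words $u_j,u_j'$ have the form $v[x,y]$, where $v$ does not involve $x$ or $y$. The factor $\operatorname{Ad}(v)^{-1}$ is absorbed in $A_2$. It therefore suffices to prove $\|\kappa(A)\|_2\le Cn$ for
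$$A=\operatorname{Ad}(w)\quad\text{or}\quad A=\operatorname{Ad}(w)L^{-1}\operatorname{Ad}(w'),\qquad w,w'\in F\text{ of bounded length}.$$

The identity $\sum_l\theta_lB\theta_l=B/n-(\operatorname{Tr}B)1$ gives
$$\kappa(\operatorname{Ad}(w))=\operatorname{Tr}\rho(w)^{-1}\cdot\rho(w)-\operatorname{Tr}\rho(w)\cdot\rho(w)^{-1}.$$
This vanishes for $w=1$. On $\mathcal A_n$ its norm is at most $2n^{5/6}$ whenever $|w|\le(\log n)^2$.

On $\mathcal A_n$, expand $L^{-1}=\frac18\sum_{m\ge0}T^m$ with $T=1-L/8$. The operator $T$ is a convex combination of operators $\operatorname{Ad}(w)$ with $w\in F$ of bounded length, and $\|T\|\le15/16$. Use the preceding bound for $m\le(\log n)^{3/2}$, and (10) for larger $m$. This gives $\|\kappa(A)\|_2\le n$ on $\mathcal A_n$ for large $n$.

Finally, $L$ is $C$-Lipschitz in operator norm, which provides $r_0$. On $\Omega$, (7) gives $\|\nabla_\xi A\|_2\le C\sqrt n\|\xi\|_2$. By (10), $\|\nabla_\xi\kappa(A)\|_2\le Cn\|\xi\|_2$, and the bound extends to the neighborhood. ∎

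### 4.3 An upper bound for the compressed derivative

Let $a$ be a rectangular matrix over $\Lambda$. Extend $X=\rho(a)$ to $G$ by choosing words for the group elements in $a$. Let $p_\eta$ and $q_\eta$ be the spectral projections of $|X|$ and $|X^*|$ for the interval $[0,\eta]$. Let $(\xi^j)$ be an orthonormal basis of $\ker D$ at $\rho$.

**Proposition 11.** *For all $\eta>0$,*
$$\mathbb E\Big[\mathbf 1_{\mathcal A_n}\sum_j\|q_\eta(\nabla_{\xi^j}X)p_\eta\|_2^2\Big]\le C\eta n^2 .$$

**Proof.** Put
$$\mathbf X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad f(t)=\sqrt{t^2+\eta^2},\qquad \Psi=\operatorname{Tr}f(\mathbf X).$$
Since $|f'|\le1$, we have $\|\operatorname{grad}\Psi\|_2\le C\sqrt n$.

Choose a smooth function $\psi:G\to[0,1]$ that has compact support in $\Omega$, equals one on $\mathcal A_n$, and has gradient bounded by $C$. Apply (8) and (9) to the field $\psi P\operatorname{grad}\Psi$. By Lemma 10,
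$$\mathbb E\Big[\psi\sum_j\nabla^2_{\xi^j}\Psi\Big]\le Cn^2,$$
where each $\xi^j$ is held fixed in the second derivative.

In an eigenbasis of $\mathbf X$, with eigenvalues $\lambda_l$,
$$\nabla_\xi^2\Psi=\operatorname{Tr}\big(f'(\mathbf X)\nabla^2_\xi\mathbf X\big)+\sum_{l,m}\frac{f'(\lambda_l)-f'(\lambda_m)}{\lambda_l-\lambda_m}\,|(\nabla_\xi\mathbf X)_{lm}|^2 .$$
The trace norm of $\nabla_\xi^2\mathbf X$ is at most $C\|\xi\|_2^2$. So the first term, summed over at most $dn^2$ directions, is $O(n^2)$.

Every divided difference is nonnegative, and it is at least $c/\eta$ when $|\lambda_l|,|\lambda_m|\le\eta$. The spectral projection of $\mathbf X$ for $[-\eta,\eta]$ is $q_\eta\oplus p_\eta$. The proposition follows. ∎

### 4.4 Overdetermined systems have no approximate solutions

A *pattern* of size $e\geq 1$ is a family of linear isometries $\iota_i,t_i:\mathbb C^{e_i}\to\mathbb C^e$, for $1\le i\le d$. Put $\mathcal Z=\bigoplus_i\operatorname{Hom}(\mathbb C^{e_i},\mathbb C^n)$. For $\varphi:\mathbb C^e\to\mathbb C^n$ and $\xi\in\mathfrak g^d$, define elements of $\mathcal Z$ by
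$$X_\rho\varphi=\big(\varphi\iota_i-\rho(x_i)^{-1}\varphi t_i\big)_i,\qquad J_\varphi\xi=(\xi_i\varphi\iota_i)_i .$$
Then
$$(\nabla_\xi X_\rho)\varphi=J_\varphi\xi-\big(\xi_i(X_\rho\varphi)_i\big)_i . \tag{11}$$
We regard $J_\varphi:\mathfrak g^d\to\mathcal Z$ as a real linear map.

Let $\mathcal B_n(\ell,\varepsilon)$ be the set of $\rho\in\mathcal A_n$ for which there are a pattern of size $e\le\ell$ and an isometry $\varphi$ such that
$$\|X_\rho\varphi\|_2\le\varepsilon,\qquad PJ_\varphi^*\text{ has at least }(2e+1)n\text{ singular values}\ge1/\ell. \tag{12}$$

**Proposition 12.** *For each $\ell$ there is $\varepsilon_\ell>0$ such that $\mathbb P_n(\mathcal B_n(\ell,\varepsilon_\ell))\to0$.*

**Proof.** Constants in this proof depend only on $g$ and $\ell$. Fix a pattern and an isometry $\varphi$, and write $J=J_\varphi$. Let $A\subset\mathcal A_n$ be the set where (12) holds with $1/\ell$ replaced by $1/2\ell$. We show that, for small $\varepsilon$,
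$$\mathbb P_n(A)\le C^n\varepsilon^{(2e+1)n}. \tag{13}$$
This suffices. The isometries have an $\varepsilon$-net of size $(C/\varepsilon)^{2en}$, and the patterns have one of size $(C/\varepsilon)^C$. Moving to a net point changes $X_\rho\varphi$ and $J$ by at most $C\varepsilon$. So $\mathbb P_n(\mathcal B_n(\ell,\varepsilon))\le C^n\varepsilon^{n-C}$, which tends to zero for a small fixed $\varepsilon$.

To prove (13), we move $A$ by many flows. On $\Omega$, the nonzero spectrum of $D^*D$ lies in $[\frac14,4d]$, and $\Pi P=P$. So we can fix $m$, independent of $n$, such that $P_0=(1-D^*D/4d)^m$ satisfies
$$\|J\Pi P_0J^*-JPJ^*\|\le1/8\ell^2 . \tag{14}$$
For $\zeta\in\mathcal Z$, let $\Phi_\zeta$ be the time-one flow of $Y_\zeta=\Pi P_0J^*\zeta$. We take $\zeta$ in the ball of radius $r$, where $r$ is a small constant, and we assume $\varepsilon\le r$. Trajectories that start in $A$ stay in the neighborhood given by Lemma 10.

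Each component of $J^*\zeta$ is a scalar matrix plus a matrix of rank at most $2e$. By (7), the operator $\nabla(P_0J^*\zeta)$ therefore has rank at most $Cn$ and norm at most $C$. Then (9) and Lemma 10 give $|\operatorname{div}Y_\zeta|\le Cn$, and (8) gives $\mathbb P_n(\Phi_\zeta A)\ge e^{-Cn}\mathbb P_n(A)$. Averaging over $\zeta$, we obtain
$$\mathbb P_n(A)\le e^{Cn}\sup_{\rho'}\frac{\operatorname{vol}\mathcal S(\rho')}{\operatorname{vol}\{\|\zeta\|_2\le r\}},\qquad \mathcal S(\rho')=\{\zeta:\|\zeta\|_2\le r,\ \rho'\in\Phi_\zeta A\}. \tag{15}$$

Suppose that $\mathcal S(\rho')$ is nonempty. Then there is $\rho_0\in A$ within distance $Cr$ of $\rho'$. The operator $\Pi P_0J^*$ is bounded, and it is $C$-Lipschitz in $\rho$ in operator norm. By (11) and Gronwall's inequality, for $\zeta,\zeta'\in\mathcal S(\rho')$,
$$\big\|X_{\Phi_\zeta^{-1}\rho'}\varphi-X_{\Phi_{\zeta'}^{-1}\rho'}\varphi+(J\Pi P_0J^*)_{\rho_0}(\zeta-\zeta')\big\|_2\le Cr\|\zeta-\zeta'\|_2 .$$
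The first two terms have norm at most $\varepsilon$.

By (14), there is a real subspace $\mathcal Z_0$ of dimension $h=(2e+1)n$ on which $(J\Pi P_0J^*)_{\rho_0}$ is bounded below by $1/8\ell^2$. If $r$ is small enough, every slice of $\mathcal S(\rho')$ parallel to $\mathcal Z_0$ thus has diameter at most $C\varepsilon$.

Let $h'=\dim_{\mathbb R}\mathcal Z\le Cn$, and let $\omega_j$ be the volume of the unit ball in $\mathbb R^j$. By Fubini's theorem, the ratio in (15) is at most
$$\frac{\omega_h\,\omega_{h'-h}}{\omega_{h'}}\Big(\frac{C\varepsilon}r\Big)^{h}\le2^{h'/2}\Big(\frac{C\varepsilon}r\Big)^{h}.$$
This proves (13). ∎

We now define the events in Theorem 1:
$$\mathcal G_n=\{\rho\in\mathcal A_n:\rho(R)=1\}\setminus\bigcup_{\ell\le\ell_n}\mathcal B_n(\ell,\varepsilon_\ell).$$
Here $\ell_n\to\infty$ slowly enough that $\mathbb P_n(\mathcal G_n)\to1$.

## 5. Limit representations

Take $n_j\to\infty$, representations $\rho_j\in\mathcal G_{n_j}$, and a free ultrafilter on the indices $j$. All limits in $j$ are along this ultrafilter. The Hilbert space ultraproduct $H$ of the spaces $\mathbb C^{n_j}$ is a unitary representation of $\Gamma$. We call it a *limit representation*.

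A sequence of matrices with bounded norms defines an operator on $H$. If their Hilbert–Schmidt norms are bounded, this operator is Hilbert–Schmidt. If their ranks are bounded, it has finite rank, and Hilbert–Schmidt inner products pass to the limit. Every finite rank operator arises in this way. We identify the finite rank operators with $H\otimes\bar H$, on which $\Gamma$ acts by conjugation.

The second inequality below is the observation of Lubotzky and Zelmanov [20] that a spectral gap implies dimension expansion.

**Lemma 13.** *For every Hilbert–Schmidt operator $W$ on $H$, and every finite-dimensional $E\subset H$,*
$$\|W\|_2^2\le C\sum_i\|x_iWx_i^{-1}-W\|_2^2,\qquad \dim E\le Cb(E).$$
*The constant depends only on $g$.*

**Proof.** For traceless $n\times n$ matrices, the first inequality follows from $L\ge\frac12$. The scalar part of a matrix of bounded rank and norm has Hilbert–Schmidt norm $O(n^{-1/2})$. So the inequality holds for finite rank $W$ on $H$, and by density for all $W$. Applying it to the orthogonal projection onto $E$ gives the second inequality. ∎

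Consequently, among the finite-dimensional subspaces that contain a given $E_0\subset H$ and minimize $b$, there is one of largest dimension. We call it a *hull* of $E_0$. A hull is closed.

Extend $P$ and $D$ complex linearly, and write $Z^\circ$ for the traceless part of a tuple of matrices.

**Lemma 14.**

*(a) Let $Z_j$ be $d$-tuples of matrices with bounded ranks and norms, and with limit $Z$. If $\|PZ_j^\circ\|_2\to0$, then $Z=\partial_2W$ for a Hilbert–Schmidt operator $W$ on $H$.*

*(b) If $E\subset H$ is closed, $W$ is Hilbert–Schmidt and $\partial_2W\in C_1(E;\bar H)$, then $W\in C_2(E;\bar H)$.*

**Proof.** (a) The matrices $W_j=(DD^*)^{-1}DZ_j^\circ$ are bounded in Hilbert–Schmidt norm, and $Z_j^\circ-D^*W_j\to0$. Let $W$ be their limit.

(b) Since $E$ is tight, it suffices to show that $W$ has finite rank. Modulo finite rank operators, $W$ commutes with each $u_i^{-1}u_i'$, and hence with each $x_i$. The same is true of $W^*W$. Put
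$$T_\varepsilon=1-\varepsilon(W^*W+\varepsilon)^{-1}.$$
This is a Hilbert–Schmidt operator with $0\le T_\varepsilon\le1$. The difference $x_iT_\varepsilon x_i^{-1}-T_\varepsilon$ has norm at most one. By the resolvent identity, its rank is bounded independently of $\varepsilon$. Lemma 13 then bounds $\|T_\varepsilon\|_2^2$ independently of $\varepsilon$. As $\varepsilon\downarrow0$, this quantity increases to the rank of $W$. ∎

A nonzero finite-dimensional $E\subset H$ defines a pattern. Identify $E$ and $E_i$ isometrically with $\mathbb C^e$ and $\mathbb C^{e_i}$. Let $\iota_i$ be the inclusion, and let $t_i=x_i|_{E_i}$. Then $X_\rho=\rho(a_E)$, where $a_E$ is a presentation matrix of $M_E$.

Let $\rho$ be a representation of $\Gamma$ on $\mathbb C^n$. Taking adjoints identifies $\mathcal Z$ antilinearly with $C_1(E;\overline{\mathbb C^n})$, and $X_\rho^*\zeta=(\partial_1\zeta^*)^*$. Define
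$$\mathcal T_\rho=\big\{\zeta\in\mathcal Z:\zeta^*\in\partial_2C_2(E;\overline{\mathbb C^n})\big\}.$$
Since $\partial_1\partial_2=0$,
$$\operatorname{range}X_\rho\subset\mathcal T_\rho^\perp,\qquad \dim\mathcal T_\rho^\perp\ge n\big(e-\chi(E)\big). \tag{16}$$

Suppose that $\zeta_j\in\mathcal T_{\rho_j}^\perp$ are unit vectors, along a sequence that defines a limit representation $H'$. Their limit $\zeta$ satisfies
$$0\ne\zeta^*\perp\partial_2C_2(E;\overline{H'}). \tag{17}$$

**Proposition 15.** *Every closed subspace $E$ of a limit representation satisfies $\chi(E)\ge0$.*

**Proof.** Suppose that $\chi(E)\le-1$. Lift the inclusion $E\subset H$ to isometries $\varphi_j:\mathbb C^e\to\mathbb C^{n_j}$. Then $X_{\rho_j}\varphi_j\to0$.

Let $\mathcal Z_j$ consist of those $\zeta\in\mathcal T_{\rho_j}^\perp$ whose components have ranges orthogonal to $\rho_j(w)\varphi_j(\mathbb C^e)$ for all words with $|w|\le\log\log n_j$. By (16), its real dimension is at least $(2e+2)n_j-o(n_j)$.

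Since $\rho_j\in\mathcal G_{n_j}$, condition (12) eventually fails for each fixed $\ell\ge e$ with $\varepsilon=\varepsilon_\ell$. Hence there are unit vectors $\zeta_j\in\mathcal Z_j$ with $PJ_{\varphi_j}^*\zeta_j\to0$.

Put $Z_j=(\varphi_j\iota_i\zeta_{j,i}^*)_i$, so that $J^*_{\varphi_j}\zeta_j=\frac12(Z_j^*-Z_j)^\circ$. The limit of $Z_j$ is $Z=\zeta^*\in C_1(E;\bar H)$. By Lemma 14(a), $Z-Z^*=\partial_2W$ with $W$ Hilbert–Schmidt.

Let $\pi$ be the orthogonal projection onto the closed span of $\Gamma E$. It commutes with $\Gamma$. The definition of $\mathcal Z_j$ gives $\pi Z(1-\pi)=Z$ and $\pi Z^*=0$. Therefore
$$Z=\partial_2\big(\pi W(1-\pi)\big).$$
By Lemma 14(b), $Z\in\partial_2C_2(E;\bar H)$. This contradicts (17). ∎

## 6. Proof of Theorem 1

A $k'\times k$ matrix $a$ over $\Lambda$ presents the module $M=\Lambda^k/\Lambda^{k'}a$. Homomorphisms $M\to H$ correspond to vectors $v\in H^k$ with $av=0$. Call $M$ *tame* if (2) holds for $a$, for some $C,\alpha,n_0$. Only small $\eta$ matters in this definition, since $\mathcal N_a(\eta)\le kn$.

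**Lemma 16.** *Tameness does not depend on the presentation. An extension of a tame module by a tame module is tame. A finitely presented module that has no nonzero homomorphism to any limit representation is tame.*

**Proof.** The number $\mathcal N_a(\eta)$ is the largest dimension of a subspace on which $\|\rho(a)v\|\le\eta\|v\|$.

Suppose that $a$ and $a'$ present the same module. Express each set of generators in terms of the other. This gives matrices $S,T,U,U'$ over $\Lambda$ with $a'S=Ua$ and $1-TS=U'a$. The map $v\mapsto\rho(S)v$ then shows that $\mathcal N_a(\eta)\le\mathcal N_{a'}(C\eta)$ for small $\eta$.

An extension has a presentation $a=\left(\begin{smallmatrix}a_1&0\\ *&a_2\end{smallmatrix}\right)$, where $a_1$ presents the submodule and $a_2$ the quotient. Consider a subspace of vectors $v=(v_1,v_2)$ on which $\|\rho(a)v\|\le\eta\|v\|$. On a further subspace of codimension at most $\mathcal N_{a_1}(\sqrt\eta)$, we have $\|v_1\|\le\sqrt\eta\|v\|$. There, for small $\eta$, the map $v\mapsto v_2$ is injective and $\|\rho(a_2)v_2\|\le C\sqrt\eta\|v_2\|$. Hence
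$$\mathcal N_a(\eta)\le\mathcal N_{a_1}(\sqrt\eta)+\mathcal N_{a_2}(C\sqrt\eta).$$

In the last case of the lemma, $\rho(a)$ is bounded below uniformly over $\rho\in\mathcal G_n$ and large $n$. Otherwise, approximate null vectors would give a nonzero solution of $av=0$ in a limit representation. ∎

**Proposition 17.** *Let $M$ be finitely presented with $\beta_0(M)=0$. Suppose that $M$ has a nonzero homomorphism to a limit representation. Then $M$ has a nonzero tame quotient $M'$ with a finite free resolution and with $\beta_1(M')=0$.*

**Proof.** Write $M=M_{E_0}$. Let $f:M\to H$ be nonzero, and let $E$ be a hull of $fE_0$. By Lemma 7, $\beta_0(M_E)=0$. By (5) and Proposition 15, $\beta_1(M_E)=\chi(E)=0$. By Lemma 7 again, $M_E$ is a quotient of $M$.

Consider all nonzero closed subspaces $E$, in all limit representations, for which $M_E$ is a quotient of $M$. Each has $\beta_0(M_E)=\beta_1(M_E)=\chi(E)=0$, by (5) and Proposition 15. Choose one with $b(E)$ least and, subject to this, with $\dim E$ largest. This is possible by Lemma 13. We show that $M'=M_E$ is tame.

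*Step 1: every solution is nondegenerate.* Let $f:M_E\to H'$ be a nonzero homomorphism to any limit representation, and let $E'$ be a hull of $fE$. By the first paragraph, $M_{E'}$ is a quotient of $M_E$, and hence of $M$. So
$$b(E)\le b(E')\le b(fE)\le b(E).$$
By (4) and Lemma 5(c), $f$ is injective on $E$ and $f(E_i)=(fE)_i$. The choice of $\dim E$ then forces $E'=fE$. Thus $fE$ is closed, and $f$ identifies $C(E;N)$ with $C(fE;N)$.

*Step 2: a lower bound on the derivative.* We claim that there are $c,\eta_0,n_0>0$ with the following property. Let $n\ge n_0$ and $\rho\in\mathcal G_n$. Let $\varphi$ and $\zeta$ have Hilbert–Schmidt norm one, with $\|X_\rho\varphi\|_2\le\eta_0$ and $\zeta\in\mathcal T_\rho^\perp$. Then
$$\sum_l\big|\langle\zeta,(\nabla_{\xi^l}X_\rho)\varphi\rangle\big|^2\ge c. \tag{18}$$
Here $(\xi^l)$ is an orthonormal basis of $\ker D$, and the inner product is the complex one.

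If the claim fails, there is a sequence $(\rho_j,\varphi_j,\zeta_j)$ with $n_j\to\infty$ along which both $X_{\rho_j}\varphi_j$ and the left side of (18) tend to zero. The limit of $\varphi_j$ defines a nonzero homomorphism $f:M_E\to H'$.

Put $Z_j=(\varphi_j\iota_i\zeta_{j,i}^*)_i$. By (11), the left side of (18) equals $\|PZ_j^\circ\|_2^2+o(1)$. The limit of $Z_j$ is $(f\otimes1)\zeta^*$. By Step 1 and Lemma 14, it belongs to $\partial_2C_2(fE;\overline{H'})$. Applying Step 1 once more gives $\zeta^*\in\partial_2C_2(E;\overline{H'})$. This contradicts (17), and proves (18).

*Step 3: counting.* Let $\eta\le\eta_0$ and $\mathcal N=\mathcal N_{a_E}(\eta)$. Since $\chi(E)=0$, (16) shows that $X_\rho$ maps a space of dimension $ne$ into the space $\mathcal T_\rho^\perp$, of dimension at least $ne$. So the range of $q_\eta$ contains $\mathcal N$ orthonormal vectors of $\mathcal T_\rho^\perp$.

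Sum (18) over these vectors and over an orthonormal basis of the range of $p_\eta$. Proposition 11 gives
$$c\,\mathbb E\big[\mathbf 1_{\mathcal G_n}\mathcal N^2\big]\le C\eta n^2 .$$
So $M_E$ is tame, with exponent $\frac12$. ∎

**Proof of Theorem 1.** Let $\mathcal C$ be the class of modules with $\beta_0=\beta_1=0$ that have a resolution by finitely generated free modules, possibly of infinite length. If $a\in M_k(\Lambda)$ is regular, then $M=\Lambda^k/\Lambda^ka$ belongs to $\mathcal C$.

The kernel of a surjection between members of $\mathcal C$ is again in $\mathcal C$. It has a resolution of the required kind by [3, Proposition 1.4]. Its $\beta_0$ and $\beta_1$ vanish by the long exact sequence and Lemma 5(a).

Suppose that $K_0=M$ is not tame. By Lemma 16, it has a nonzero homomorphism to a limit representation. By Proposition 17, it has a nonzero tame quotient $K_0/K_1\in\mathcal C$. Then $K_1\in\mathcal C$, and $K_1$ is not tame, again by Lemma 16.

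Repeating this argument produces an infinite chain of the kind excluded by Proposition 8. Hence $M$ is tame, which is (2). The bound on the least singular value follows from Markov's inequality with $\eta=n^{-2/\alpha}$. ∎

## 7. Proofs of Theorems 2 and 3

By Magee's theorem [23], $\mathbb E\operatorname{Tr}\rho_n(\gamma)=O(1)$ for each $\gamma\ne1$. The functions $n^{-1}\operatorname{Tr}\rho_n$ are random points of the compact convex set of normalized positive definite class functions on $\Gamma$. Every subsequential limit of their laws has barycenter $\delta_1$. This is an extreme point, because all nontrivial conjugacy classes of $\Gamma$ are infinite. Therefore $n^{-1}\operatorname{Tr}\rho_n(\gamma)\to\delta_1(\gamma)$ in probability.

The norms $\|\rho_n(a)\|$ are uniformly bounded. So the empirical measure $\nu_n$ of the singular values of $\rho_n(a)$ converges weakly in probability to $\nu_a$.

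**Proof of Theorem 2.** For a probability measure $\nu$ on $[0,\infty)$,
$$\int\big(\log\max(s,\varepsilon)-\log s\big)\,d\nu(s)=\int_0^\varepsilon\nu([0,\eta])\,\frac{d\eta}\eta . \tag{19}$$
For $\nu=\nu_n$, Theorem 1 bounds the expectation of (19) on $\mathcal G_n$ by $C\varepsilon^\alpha$.

Passing to the limit in (2) gives $\nu_a([0,\eta])\le C\eta^\alpha$. So (19) is at most $C\varepsilon^\alpha$ for $\nu=\nu_a$ as well. In particular, $\Delta(a)>0$.

For fixed $\varepsilon$, the integrals of $\log\max(s,\varepsilon)$ against $\nu_n$ converge in probability to the integral against $\nu_a$. Let $n\to\infty$ and then $\varepsilon\downarrow0$. ∎

**Proof of Theorem 3.** Complex scalars are central in $\mathcal D$. Hence eigenvectors of $a$ in $\mathcal D^k$ for distinct complex eigenvalues are linearly independent over $\mathcal D$. It follows that $a-z$ is regular for all but at most $k$ values of $z\in\mathbb C$.

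By Theorem 2, for almost every $z$,
$$U_n(z):=\int\log|z-\lambda|\,dL_{\rho_n(a)}(\lambda)\longrightarrow U(z):=\log\Delta(a-z)\quad\text{in probability}.$$
The functions $U_n$ and $U$ are logarithmic potentials of probability measures supported in a fixed disc. They are therefore bounded in $L^2(K)$ by a deterministic constant, for each compact $K\subset\mathbb C$. Uniform integrability gives $\mathbb E\|U_n-U\|_{L^1(K)}\to0$.

For $\psi\in C_c^\infty(\mathbb C)$, we conclude that
$$\int\psi\,dL_{\rho_n(a)}=\frac1{2\pi}\int U_n\,\nabla^2\psi\longrightarrow\frac1{2\pi}\int U\,\nabla^2\psi=\int\psi\,d\mu_a$$
in probability. ∎

## 8. Extension to the unitary group

Let $z_1,\dots,z_d$ be independent uniform points of the unit circle, independent of $\rho_n$. Define a random representation $\tilde\rho_n:\Gamma\to U(n)$ by $\tilde\rho_n(x_i)=z_i\rho_n(x_i)$. Its law is given by (1) with $d\rho$ replaced by Haar measure on $U(n)^d$.

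**Theorem 18.** *Theorems 2 and 3 hold with $\tilde\rho_n$ in place of $\rho_n$.*

**Proof.** For fixed $z_1,\dots,z_d$, the map $x_i\mapsto z_ix_i$ is a trace preserving $*$-automorphism $\sigma$ of $\Lambda$, and $\tilde\rho_n(a)=\rho_n(\sigma a)$. The automorphism $\sigma$ preserves regularity, the Fuglede–Kadison determinant and the Brown measure. Apply Theorems 2 and 3 conditionally on the $z_i$, and then use dominated convergence. ∎
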